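\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[A chiral central charge in dimension $4k+2$]{The spin orientation and a chiral central charge in dimension $4k+2$}
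\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a chiral central charge for interacting lattice systems in every dimension $4k+2$, without assuming any symmetry.
It is the integral, from infinite temperature to the ground state, of a closed one-form on the space of Gibbs states with decaying correlations.
For free fermions it is half the Chern number times a coefficient of the Hirzebruch series of the spin orientation, in agreement with the prediction of Freed and Hopkins.
Consequently, superconductors with different integer $KO$-indices are separated by a phase transition however strong the interactions are, and their chiral surfaces cannot be gapped without one.
Our argument allows this transition to lie at positive temperature.
Invariance under all gapped paths at zero temperature remains open for $k\geq1$.
\end{abstract}
\maketitle

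\section{Introduction}
\subsection{Rapid Summary}
The power series
\begin{equation}\label{eq:series}
    \frac{x/2}{\sinh(x/2)}=\sum_{n\geq 0}\hat a_nx^n=1-\frac{x^2}{24}+\frac{7x^4}{5760}-\dots
\end{equation}
plays two roles in the theory of fermions.
\begin{enumerate}
    \item[(a)] It is the Hirzebruch series of the Clifford orientation $M\Spin\to KO$, and it determines this $\mathbb{E}_\infty$-map \cite[App.~B]{Aretz}. The Anderson dual of the orientation is conjectured to say which free fermion phases survive interactions \cite{FH}.
    \item[(b)] It is the Fourier transform of the density of the Fermi--Dirac distribution:
    \begin{equation}\label{eq:fourier}
        \frac{x/2}{\sinh(x/2)}=\int_\R \frac{e^{ixE/2\pi}}{4\cosh^2(E/2)}\,dE\,.
    \end{equation}
\end{enumerate}
We build an invariant of interacting lattice Hamiltonians whose value on free fermions is computed by (b) and is the number predicted by (a).

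\subsection{Linear Overview}
Free fermion systems without symmetry in dimension $d=2m\equiv2\bmod4$ have an index in $\pi_{2-d}KO\cong\Z$ \cite{Kitaev09}.
It is detected by the top Chern number $\Ch$.
According to \cite{FH}, the associated invertible field theory has as anomaly polynomial the degree $d+2$ part of $\frac12\Ch\cdot\hat A$.
The index should therefore survive interactions.
For $d=2$ the interacting invariant is the chiral central charge.
For $d\geq 6$ the difficulty is that a lattice Hamiltonian comes with no rule for placing it on a manifold with nonzero Pontryagin classes.

We curve the time direction instead.
Let $K=\sum_xK_x$ be a local Hamiltonian, with the inverse temperature absorbed.
Section~\ref{sec:gauging} couples $K$ to a gauge field $a$ for its own time evolution.
The result is a series of nested commutators
\[
    K^a=K+\frac i2\sum_{x,y}a(x,y)[K_y,K_x]+\dots,
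\]
which we obtain from a universal Maurer--Cartan element.
In Section~\ref{sec:form} we let $a_j$ have a vortex along the $j$th of $m$ transverse subspaces of codimension two, and put
\[
    W(K)=\partial_{s_1}\cdots\partial_{s_m}\big|_{s=0}\log\tr\exp\bigl(-K^{s_1a_1+\dots+s_ma_m}\bigr)\,.
\]
The one-form $\omega$ is the part of $dW$ that comes from varying $K$ near a point where all the vortices meet.

In the following statements the lattice is $(\Z/L)^d$, and $\approx$ means equality up to an error smaller than every power of $1/L$.
A Hamiltonian $H$ is \emph{regular} if its Gibbs states at all inverse temperatures $0\leq \beta\leq\beta_L=(\log L)^2$ have decaying correlations at macroscopic distances.
Our notion of a \emph{gapped} Hamiltonian includes a bound on the density of excited states (Definition~\ref{def:gapped}).

\begin{introtheorem}[Theorems~\ref{thm:closed} and~\ref{thm:invariance}]\label{thm:A}
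    Let $d=2m$. The form $\omega$ is closed on families of Gibbs states with decaying correlations.
    For a regular gapped Hamiltonian $H$ of spins or fermions, the quantity
    \[
        \nu(H)=\frac1{2\pi\,m!}\int_0^{\beta_L}\omega_{\beta H}(H)\,d\beta
    \]
    is additive under stacking and constant along paths of regular gapped Hamiltonians.
    It vanishes if $H$ is a sum of commuting local terms.
\end{introtheorem}

Translation invariance is not assumed, and the interactions need not be small.
Section~\ref{sec:free} evaluates the invariant on Clifford algebras.

\begin{introtheorem}[Theorem~\ref{thm:free}]\label{thm:B}
    Let $H$ be a gapped, translation invariant, finite-range free fermion Hamiltonian in dimension $d=2m$. Then $H$ is regular and
    \[
        \nu(H)\approx\pm\tfrac12\Ch(H)\,\hat a_{m+1}\,,
    \]
    where the sign depends only on $d$.
\end{introtheorem}

Up to sign, this is the coefficient of $x^{m+1}$ in $\frac12\Ch\cdot\hat A$ evaluated on a plane bundle with Euler class $x$.
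It equals $\pm c/24$ for $d=2$ and $\pm7\Ch/11520$ for $d=6$.
Since $\hat a_n\neq0$ for all even $n$, the invariant detects the $KO$-index in every dimension $4k+2$.

For a system with boundary there is a variant that needs a single temperature.
We call $K$ \emph{frozen} in a region if its terms do not fluctuate there.

\begin{introtheorem}[Theorems~\ref{thm:boundary} and~\ref{thm:free}]\label{thm:C}
    Consider Hamiltonians $K$ on a cube which are frozen near its center and whose Gibbs states have decaying correlations.
    Then $W(K)$ is constant in families, and $W(K)\approx0$ if $K$ is frozen everywhere.
    For the restriction of a free fermion Hamiltonian $\beta_LH$ to the cube, $W\approx2\pi\,m!\,\nu(H)$.
\end{introtheorem}

Section~\ref{sec:applications} draws the consequences.

\begin{corollary}[Corollaries~\ref{cor:transition} and~\ref{cor:surface}]
    Let $d\equiv2\bmod4$.
    \begin{enumerate}
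        \item Along every path of interacting Hamiltonians between two free fermion systems with different Chern numbers, either the system ceases to be gapped or correlations cease to decay at some temperature.
        \item The surface of a free fermion system with $\Ch\neq0$ cannot be gapped by switching on interactions while the correlations at inverse temperature $\beta_L$ keep decaying.
    \end{enumerate}
\end{corollary}

This falls short of the conjecture in \cite{FH}, which says that the gap must close.
We do not prove that statement.
Proposition~\ref{prop:period} reduces it to the vanishing of the periods of $\omega$.

\subsection{Related Work}
Our starting point is Aretz's construction \cite{Aretz} of the Atiyah--Bott--Shapiro orientation \cite{ABS} and its twisted variants, together with his discussion of their conjectural role for interacting phases.

For $d=2$, Theorem~\ref{thm:A} is a version of the work of Kitaev \cite[App.~D]{Kitaev06} and of Kapustin and Spodyneiko \cite{KS19,KS20}.
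They integrate a variation of the energy magnetization along a path without phase transitions, and they evaluate the result for free fermions.
Only the first-order term of $K^a$ is needed there.
Sopenko \cite{Sopenko} constructs a zero-temperature index for two-dimensional invertible phases; see also \cite{JST}.
In higher dimensions, Kapustin and Sopenko \cite{KSo} define Hall and Berry invariants, which require a Lie group symmetry or a family of states.
We know of no earlier lattice definition of the purely gravitational response for $d\geq6$.

Twisting the time direction goes back to Luttinger \cite{Luttinger}.
In continuum field theory, gravitational anomalies are related to Chern--Simons terms for the thermal circle \cite{JLY}.
Golkar and Son \cite{GS} deduce a perturbative non-renormalization statement from gauge invariance, and Lemma~\ref{lem:away} follows the same principle.
Loganayagam and Sur\'owka \cite{LS} found the series \eqref{eq:series} in the thermodynamics of free Weyl fermions.
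The new ingredient here is a covariant coupling, to all orders, for arbitrary lattice Hamiltonians.

\subsection{AI usage disclosure}
This article, including its proofs, was written by a language model.

\subsection{Conventions}
Let $d=2m\geq2$. We embed $\Lambda=(\Z/L)^d$ in the macroscopic torus $X=(\R/\Z)^d$ by $x\mapsto x/L$.
Subsets of $X$ are independent of $L$, and distances between sites are measured in lattice units.
Operators and numbers are sequences indexed by $L$.
A sequence is \emph{negligible} if its norm is $O(L^{-N})$ for all $N$, \emph{moderate} if it is $O(L^N)$ for some $N$, and \emph{slow} if it is $O(L^\epsilon)$ for all $\epsilon>0$.
We write $A\approx B$ if $A-B$ is negligible.
The words \emph{closed} and \emph{constant} are understood up to $\approx$.
All estimates, whether assumed or proved, are uniform in the lattice sites and in the parameters of a family.

\section{Gauging the Time Evolution}\label{sec:gauging}
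\subsection{Potentials}
Each site carries a super Hilbert space whose dimension is bounded independently of $L$.
Observables act on the graded tensor product, so even operators with disjoint supports commute.
A moderate operator $A$ is \emph{localized} in a closed set $Y\subset X$ if, for every neighborhood $O$ of $Y$, there is an operator $A_O\approx A$ supported on $\Lambda\cap O$.

\begin{definition}
    A \emph{potential} is a family $K=(K_x)_{x\in\Lambda}$ of slow, even, self-adjoint operators such that, for every $\epsilon>0$, each $K_x$ is supported within distance $L^\epsilon$ of $x$ up to a negligible error.
    It is \emph{supported} in $Y$ if $K_x=0$ for $x\notin Y$.
    A \emph{family} of potentials depends smoothly on a parameter in a compact cube, and its first derivatives are again potentials.
\end{definition}

We also write $K$ for $\sum_xK_x$.
Bounded interactions of finite range or with superpolynomially decaying tails are examples.
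We use the Lieb--Robinson bound \cite{LR,NSY}, applied to a truncation of $K$, in the following form.
\begin{itemize}
    \item[(LR)] For every $\epsilon>0$ there is an $\epsilon'>0$ such that evolution by a potential for a time $|t|\leq L^{\epsilon'}$ enlarges the support of a moderate operator by at most $L^\epsilon$, up to a negligible error. The potential may depend on time.
\end{itemize}

Let $\rho=e^{-K}/\tr e^{-K}$ and $\langle A\rangle=\tr(\rho A)$.

\begin{definition}
    A potential $K$ \emph{clusters} if $\langle AB\rangle\approx\langle A\rangle\langle B\rangle$ for all even operators $A,B$ localized in disjoint closed sets.
    It is \emph{frozen} near $Y$ if
    \[
        \bigl\|(K_x-\langle K_x\rangle)\rho^{1/2}\bigr\|_2\approx0
    \]
    for all $x$ in some neighborhood of $Y$. Here $\|\cdot\|_p$ denotes the Schatten norm.
\end{definition}

For instance, $K$ clusters if connected correlations at distance $r$ are bounded by $L^Ce^{-r/\xi}\|A\|\|B\|$ with $\xi\leq \sqrt L$.
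For moderate, even, self-adjoint operators $B_0,\dots,B_n$, define the cumulant
\[
    (B_0;\dots;B_n)=\partial_{\varepsilon_0}\cdots\partial_{\varepsilon_n}\big|_{\varepsilon=0}\log\tr\exp\Bigl(-K-\sum_i\varepsilon_iB_i\Bigr)\,.
\]
The next lemma is proved in Appendix~\ref{app:cumulants}.

\begin{lemma}\label{lem:cumulants}
    The cumulant $(B_0;\dots;B_n)$ is negligible in each of the following cases.
    \begin{enumerate}
        \item $K$ clusters, and the $B_i$ fall into two nonempty groups which are localized in disjoint closed sets.
        \item $n\geq1$ and $\|B_i\rho^{1/2}\|_2\approx0$ for all $i\geq1$.
    \end{enumerate}
\end{lemma}

\subsection{A universal Maurer--Cartan element}
A \emph{cochain} on a set is a real antisymmetric function of two points.
The coboundary of a function $f$ is $df(x,y)=f(y)-f(x)$.
A time shift by the position-dependent amount $f$ is generated by $\sum_xf(x)K_x$.
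These generators do not commute, so minimal coupling is unavailable.
We correct them order by order in the gauge field.

Let $C^0_N=\R^N$ and let $C^1_N$ be the space of cochains on $\{1,\dots,N\}$.
The abelian Lie algebra $C^0_N$ acts on $C^1_N$ by the translations $a\mapsto a+df$.
Let
\[
    \Omega^p_N=\operatorname{Pol}(C^1_N)\otimes\textstyle\bigwedge^p(C^0_N)^*
\]
be its Chevalley--Eilenberg complex with polynomial coefficients.
Denote the differential by $\delta$, and contraction with the constant function $1$ by $\iota$.
Since $d1=0$, we have $\delta\iota+\iota\delta=0$.

Let $\Lie(N)$ be the space of multilinear Lie polynomials in $N$ letters, and put
\[
    \mathcal N^p=\prod_{N\geq1}\bigl(\Lie(N)\otimes\Omega_N^p\bigr)_{S_N}\,.
\]
This is a differential graded Lie algebra.
The bracket of $\ell\otimes\alpha$ and $\ell'\otimes\alpha'$ is $[\ell,\ell']\otimes(\alpha\wedge\alpha')$, where the two factors use disjoint sets of letters.
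The operator $\iota$ is a derivation of degree $-1$.

\begin{proposition}\label{prop:mc}
    There is an element $\bG=\sum_N\bG_N\in\mathcal N^1$ with $\delta\bG=\frac12[\bG,\bG]$, such that $\bG_1$ is the single letter tensored with the form $f\mapsto f(1)$ and $\bG_N$ is homogeneous of degree $N-1$ in $a$.
    The element $\bK=\iota\bG\in\mathcal N^0$ satisfies
    \[
        \delta\bK=[\bG,\bK]\,.
    \]
\end{proposition}
\begin{proof}
    Split $C_N^0=\R1\oplus U$ and $C^1_N=dU\oplus U'$ orthogonally.
    Then $\Omega_N^\bullet$ is the tensor product of three complexes: the polynomial de Rham complex of $U$, an exterior algebra on one generator, and $\operatorname{Pol}(U')$.
    The last two have zero differential.
    Hence the radial homotopy on $U$ provides a primitive for every closed element of $\Omega^2_N$.
    This homotopy is $S_N$-equivariant and raises the polynomial degree by one.

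    Suppose that $\bG_i$ has been constructed for $i<N$.
    By the Jacobi identity, $\frac12\sum_{i+j=N}[\bG_i,\bG_j]$ is closed.
    It has degree $N-2$ in $a$, and we let $\bG_N$ be its radial primitive.
    Finally,
    \[
        \delta\iota\bG=-\tfrac12\iota[\bG,\bG]=[\bG,\iota\bG]\,.\qedhere
    \]
\end{proof}

Let $K$ be a potential and $a$ a cochain on $\Lambda$.
We evaluate $\ell\otimes\alpha\in\mathcal N^p$ on functions $f_1,\dots,f_p$ as
\[
    \sum_{\mathbf x\in\Lambda^N}\alpha(\mathbf x^*a)(\mathbf x^*f_1,\dots,\mathbf x^*f_p)\;\ell(K_{x_1},\dots,K_{x_N})\,,
\]
using the bracket $i[\,\cdot\,,\cdot\,]$ on self-adjoint operators.
Evaluation respects brackets and differentials.
Write $K^a$ and $G^a(f)$ for the values of $\bK$ and $\bG$.
They are formal power series in $a$, and Proposition~\ref{prop:mc} says that
\begin{equation}\label{eq:covariance}
    \partial_t\big|_{t=0}K^{a+t\,df}=i[G^a(f),K^a]\,.
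\end{equation}
By homogeneity, $(\lambda K)^a=\lambda K^{\lambda a}$ for real $\lambda$.

\subsection{The twisted free energy}
Let $a_1,\dots,a_m$ be bounded cochains and put $a=\sum_js_ja_j$.
We work modulo $s_1^2,\dots,s_m^2$, so only Lie polynomials with at most $m+1$ letters occur.
Writing $[s]$ for the coefficient of $s_1\cdots s_m$, we define
\[
    W(K)=[s]\log\tr e^{-K^a}\,.
\]

\begin{example}\label{ex:six}
    Write $K^a=K+\sum_{S\neq\emptyset}J_S\prod_{j\in S}s_j$.
    Then $W(K)$ is the sum of the cumulants $(J_{S_1};\dots;J_{S_n})$ over all partitions of $\{1,\dots,m\}$.
    For $d=2$ it is the energy current $-\langle J_1\rangle$. For $d=6$ it is
    \[
        (J_1;J_2;J_3)+(J_{12};J_3)+(J_{13};J_2)+(J_{23};J_1)-\langle J_{123}\rangle\,.
    \]
\end{example}

\begin{lemma}\label{lem:exact}
    The following identities hold exactly, for every potential.
    \begin{enumerate}
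        \item $W=0$ if one of the $a_j$ is a coboundary.
        \item $W(K)=0$ if the $K_x$ commute. Adding scalars to the $K_x$ does not change $W(K)$.
        \item $W(K\otimes1+1\otimes K')=W(K)+W(K')$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    If $a_j=df$, then \eqref{eq:covariance} gives $\partial_{s_j}\tr e^{-K^a}=-i\tr\bigl(e^{-K^a}[G^a(f),K^a]\bigr)=0$ at $s_j=0$.
    The other assertions hold because $K^a-K$ is a sum of nested commutators.
\end{proof}

\section{The closed form $\omega$}\label{sec:form}
\subsection{Vortices}
We now fix the cochains.
Let $\psi\colon\R/L\Z\to\R$ be the indicator function of $[0,1]$.
Let $\varphi$ be the continuous function that rises linearly from $0$ to $1$ on $[0,1]$, falls linearly back to $0$ on $[\lfloor L/2\rfloor,\lfloor L/2\rfloor+1]$, and is locally constant elsewhere.
Define $a_j(x,y)$ as the integral of
\[
    \varphi(z_{2j-1})\,\psi(z_{2j})\,dz_{2j}
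\]
along the shortest segment from $x$ to $y$, and as zero if that segment is not unique.
In the $j$th coordinate plane, this form has flux $1$ through the plaquette at the origin and flux $-1$ through a distant plaquette.
Macroscopically, its flux lies on
\[
    \Sigma_j=\bigl\{z\in X: z_{2j}=0,\ z_{2j-1}\in\{0,\tfrac12\}\bigr\}\,.
\]
On a small closed ball disjoint from $\Sigma_j$, the cochain $a_j$ is the coboundary of a bounded function once $L$ is large.
The intersection $Z=\bigcap_j\Sigma_j$ consists of $2^m$ points, one of which is the origin.

Write $DW[V]$ and $D^2W[V,V']$ for the derivatives of $W$ at $K$ in the directions of potentials $V$ and $V'$.
Let $\chi$ be the indicator function of the ball of radius $1/16$ about $0\in X$, and put $(\chi V)_x=\chi(x)V_x$.

\begin{definition}
    We set $\omega_K(V)=DW[\chi V]$.
\end{definition}

\subsection{Locality}
In this subsection $K$ clusters, $V$ is supported in a closed set $Y$, and $V'$ is any potential.

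\begin{lemma}\label{lem:local}
    \leavevmode
    \begin{enumerate}
        \item Up to negligible errors, $DW[V]$ and $D^2W[V,V']$ depend on the cochains $a_j$ only through their restrictions to any given neighborhood of $Y$.
        \item If $V'$ is supported in a closed set disjoint from $Y$, then $D^2W[V,V']\approx0$.
        \item If $K$ is frozen near $Y$, then $DW[V]\approx0$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    As in Example~\ref{ex:six}, each derivative is a finite sum of cumulants with at most $m+2$ entries.
    The entries are coefficients of $(K+\varepsilon V+\varepsilon'V')^a$, and exactly one of them contains $V$.
    Each entry is a sum of nested commutators indexed by tuples of sites.
    Such a commutator is negligible unless its tuple has diameter at most $L^{1/2}$.

    Partition $X$ into finitely many cubes of diameter at most $\eta$, where $\eta>0$ is small and independent of $L$.
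    Split each entry according to the cube containing the first site of the tuple.
    Each piece is localized in the corresponding closed cube.
    A piece containing $V$ is negligible unless its closed cube meets $Y$.
    By Lemma~\ref{lem:cumulants}(1), a cumulant of pieces is negligible unless the union of their closed cubes is connected.
    Thus only tuples within macroscopic distance $(m+3)\eta$ of $Y$ contribute.
    This proves (1) and (2).

    For (3), choose $\eta$ so small that $K$ is frozen at all contributing sites.
    By Lemma~\ref{lem:exact}(2) we may assume $\langle K_x\rangle=0$.
    Every piece $B$ not containing $V$ is a sum of words in these $K_x$, so $\|B\rho^{1/2}\|_2\approx0$.
    Lemma~\ref{lem:cumulants}(2) disposes of the cumulants with at least two entries.
    The remaining cumulant is the expectation of a sum of words of length $m+1\geq2$, each with a single letter from $V$.
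    Every such word begins or ends with some $K_x$, so its expectation is negligible by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:away}
    If $Y\cap Z=\emptyset$, then $DW[V]\approx0$ and $D^2W[V,V']\approx0$.
\end{lemma}
\begin{proof}
    By compactness and linearity, we may assume that $Y$ lies in the interior of a small closed ball which misses some $\Sigma_j$.
    On this ball $a_j=df$. Extend $f$ by zero.
    By Lemma~\ref{lem:local}(1), we may replace $a_j$ by $df$ everywhere.
    After this replacement $W$ vanishes identically by Lemma~\ref{lem:exact}(1), and so do its derivatives.
\end{proof}

\subsection{Closedness and invariance}
\begin{theorem}\label{thm:closed}
    For every clustering family $K^{t,u}$ of potentials,
    \[
        \partial_u\bigl(\omega_K(\partial_tK)\bigr)\approx\partial_t\bigl(\omega_K(\partial_uK)\bigr)\,.
    \]
    If $K$ clusters and is frozen near the origin, then $\omega_K(V)\approx0$ for every potential $V$.
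\end{theorem}
\begin{proof}
    The terms $DW[\chi\,\partial_t\partial_uK]$ and $D^2W[\chi\,\partial_tK,\chi\,\partial_uK]$ occur on both sides.
    The difference of the two sides is therefore
    \[
        D^2W[\chi\,\partial_tK,(1-\chi)\partial_uK]-D^2W[\chi\,\partial_uK,(1-\chi)\partial_tK]\,.
    \]
    Let $\chi'$ be the indicator function of a smaller ball about the origin, and write $\chi=\chi'+(\chi-\chi')$ in the first argument of each term.
    The contribution of $\chi'$ is negligible by Lemma~\ref{lem:local}(2), and that of $\chi-\chi'$ by Lemma~\ref{lem:away}.
    The second assertion follows from the same splitting, using Lemma~\ref{lem:local}(3) for $\chi'$.
\end{proof}

Let $Q=[-1/8,1/8]^d\subset X$. The origin is the only point of $Z$ in this cube.

\begin{theorem}\label{thm:boundary}
    Let $K^u$ be a clustering family of potentials supported in $Q$. Then
    \[
        \partial_uW(K^u)\approx\omega_{K^u}(\partial_uK^u)\,.
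    \]
    In particular, $W(K^u)$ is constant if the family is frozen near the origin.
    Moreover, $W(K)\approx0$ for every potential $K$ that is frozen on all of $X$.
\end{theorem}
\begin{proof}
    The potential $(1-\chi)\partial_uK^u$ is supported away from $Z$.
    Lemma~\ref{lem:away} gives the formula, and Theorem~\ref{thm:closed} gives the constancy.
    If $K$ is frozen everywhere, then $\|J_S\rho^{1/2}\|_2\approx0$ for all $S$.
    Hence every cumulant in Example~\ref{ex:six} is negligible, by Lemma~\ref{lem:cumulants}(2) or, for a single entry, by Cauchy--Schwarz.
\end{proof}

\begin{definition}\label{def:gapped}
    Put $\beta_L=(\log L)^2$.
    A potential $H$ is \emph{gapped} if it has a unique ground state $\Omega$, of energy $E_0$, its spectral gap is bounded below independently of $L$, and
    \[
        \tr e^{-\beta_L(H-E_0)}\approx1\,.
    \]
    It is \emph{adapted} if $\Omega$ is an eigenvector of every $H_x$.
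    It is \emph{regular} if the family $\beta H$, $0\leq\beta\leq\beta_L$, clusters.
\end{definition}

The trace condition follows from the gap if there are at most $L^{C(1+E)}$ states of energy below $E_0+E$.

Every gapped $H$ has an adapted decomposition, by a device of Kitaev \cite[App.~D]{Kitaev06}.
Take a real Schwartz function $w$ of integral one whose Fourier transform vanishes at all frequencies of modulus at least half the gap, and replace $H_x$ by
\begin{equation}\label{eq:filter}
    \int_\R w(t)\,e^{itH}H_xe^{-itH}\,dt\,.
\end{equation}
These operators sum to $H$ and have no matrix elements between $\Omega$ and the excited states.
By (LR) and Duhamel's formula, \eqref{eq:filter} takes families of potentials to families of potentials.

\begin{theorem}\label{thm:invariance}
    For a regular gapped $H$, choose an adapted decomposition and put
    \[
        \nu(H)=\frac1{2\pi\,m!}\int_0^{\beta_L}\omega_{\beta H}(H)\,d\beta\,.
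    \]
    Up to negligible errors, $\nu(H)$ is independent of the decomposition, additive under stacking, and constant in families of regular gapped potentials.
    It vanishes if $H$ is the sum of a potential with commuting terms.
\end{theorem}
\begin{proof}
    Let $H^u$ be a regular, gapped and adapted family.
    Apply Theorem~\ref{thm:closed} to $K^{t,u}=t\beta_LH^u$ and integrate over $t\in[0,1]$:
    \[
        2\pi\,m!\,\partial_u\nu(H^u)\approx\Bigl[\omega_K(\partial_uK)\Bigr]_{t=0}^{t=1}\,.
    \]
    At $t=0$ we have $\partial_uK=0$.
    At $t=1$ the Gibbs state is negligibly close to the ground state in trace norm, so $K$ is frozen and $\omega_K\approx0$.
    Thus $\nu(H^u)$ is constant.

    Two adapted decompositions of the same operator are joined by a linear path of adapted decompositions, so they give the same value.
    A general family can be adapted by \eqref{eq:filter}.
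    Additivity follows from Lemma~\ref{lem:exact}(3).
    Finally, a commuting decomposition is adapted because the ground state is unique.
    The terms of $\beta H+\varepsilon\chi H$ then commute, and $\omega_{\beta H}(H)=0$ by Lemma~\ref{lem:exact}(2).
\end{proof}

\section{Free fermions and the Hirzebruch series}\label{sec:free}
\subsection{Clifford algebras}
Suppose that each site carries the same even number of Clifford generators, with $\gamma_p\gamma_q+\gamma_q\gamma_p=2\delta_{pq}$.
For a Hermitian antisymmetric matrix $k$, put $\Gamma(k)=\frac14\sum_{p,q}k_{pq}\gamma_p\gamma_q$.
Then $\Gamma$ preserves the bracket $i[\,\cdot\,,\cdot\,]$, and
\begin{equation}\label{eq:F}
    \log\tr e^{-\Gamma(k)}=\tr F(k)\,,\qquad F(E)=\tfrac12\log\bigl(2\cosh(E/2)\bigr)\,.
\end{equation}
The construction of Section~\ref{sec:gauging} applies to any family of Hermitian matrices $(k_x)$.
If they are antisymmetric and $K_x=\Gamma(k_x)$, then $K^a=\Gamma(k^a)$.

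Let $h$ be Hermitian, antisymmetric, translation invariant and of finite range on $\Z^d$.
Suppose that its spectrum $\spec(h)$ misses $[-4\Delta,4\Delta]$ for some $\Delta>0$.
Let $P_\pm$ be its positive and negative spectral projections.
We define $\Ch$ as the integral of the Chern character of $P_-$ over the Brillouin torus.
We use the same letters for the induced operators on $\Lambda$, and put $H=\Gamma(h)$.

Let $1_x$ be the projection onto the modes at $x$. The matrices
\[
    h_x=\tfrac12\sum_\pm P_\pm(1_xh+h1_x)P_\pm
\]
are Hermitian and antisymmetric, decay rapidly away from $x$, sum to $h$ and commute with $P_-$.
Hence $H_x=\Gamma(h_x)$ is an adapted decomposition.
The potential $H$ is gapped, since $\tr e^{-\beta_L(H-E_0)}=\prod_{E>0}(1+e^{-\beta_LE})$, where $E$ runs over the positive eigenvalues of $h$.
From now on, let $k_x=h_x$ for $x\in Q$ and $k_x=0$ otherwise. Put $H_Q=\Gamma(k)$.

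We will use the locality of the functional calculus.
Let $G$ be a smooth function, possibly depending on $L$, such that $G'$ is supported in a fixed interval and has slow derivatives of every order.
The Fourier transform of $G'$ is negligible for $|t|\geq L^{\epsilon'}$, even against polynomial weights.
The one-particle propagation bound and the Dyson series, which is finite in $s$, then give the following.
\begin{itemize}
    \item[(FC)] Matrix elements of $G(k^a)$ and $G'(k^a)$ between sites at distance at least $L^\epsilon$ are negligible. Near a closed set $Y$, they change negligibly if $(k_x)$ and $a$ are modified outside a neighborhood of $Y$.
\end{itemize}
The same holds for the other one-particle operators below.
It applies to $G(E)=F(\beta E)$ with $0\leq\beta\leq2\beta_L$, because this function may be modified away from the bounded spectrum.

\begin{lemma}\label{lem:gaussian}
    The potentials $\beta H$ and $\beta H_Q$ cluster for $0\leq\beta\leq2\beta_L$.
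    For $\beta_L\leq\beta\leq2\beta_L$, the potential $\beta H_Q$ is frozen near the origin and
    \[
        W(\beta H_Q)\approx2\pi\,m!\,\nu(H)\,.
    \]
\end{lemma}
\begin{proof}
    The Gibbs states are quasi-free, with covariance matrices given by $\tanh(\beta h/2)$ and $\tanh(\beta k/2)$.
    Let $\partial_p$ be half the supercommutator with $\gamma_p$. This map has norm at most one.
    By Wick's theorem, the derivative of a quasi-free expectation $\langle A\rangle$ in the $(p,q)$ entry of the covariance has modulus $|\langle\partial_p\partial_qA\rangle|\leq\|A\|$.
    Covariances form a convex set, so negligibly close covariances give negligibly close states.

    By (FC), the covariance on the union of two disjoint closed sets is negligibly close to its block diagonal part. This proves clustering.
    For $\beta\geq\beta_L$, the covariance of $\beta H_Q$ near the origin is negligibly close to that of $\Omega$, so $\beta H_Q$ is frozen there.
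    By \eqref{eq:F},
    \[
        \omega_{\beta H_Q}(H_Q)=[s]\tr\Bigl(F'\bigl((\beta k)^a\bigr)\,\partial_\varepsilon\big|_{0}(\beta k+\varepsilon\chi k)^a\Bigr)\,.
    \]
    By (FC) we may replace $k$ by $h$ here, so $\omega_{\beta H_Q}(H_Q)\approx\omega_{\beta H}(H)$.
    Now integrate Theorem~\ref{thm:boundary}, starting from $W(0)=0$.
\end{proof}

\subsection{The spectral response}
For a function $G$ as above with $G'=g$, put
\[
    T(g)=[s]\tr G(k^a)\,.
\]
This is independent of the choice of primitive.
Let $\mathcal D$ be the space of sequences of smooth functions supported in $[-2\Delta,2\Delta]$ whose derivatives of every order $\geq 0$ are slow.
We show that a state of energy $E$ responds to $a$ as a particle of charge $E$ responds to a magnetic field.

For a matrix $b$, define the Peierls substitution by $(b^{\mathrm P})_{xy}=e^{-ia(x,y)}b_{xy}$.
On $\Z^d$, let $a_j$ have unit flux through a single plaquette of the $j$th plane.
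Let $P_-^{\mathrm P}$ be the negative spectral projection of $h^{\mathrm P}$, and put
\[
    \sigma=\sum_{x\in\Z^d}[s]\tr(P^{\mathrm P}_-)_{xx}\,.
\]
The quantity $[s]\tr(P^{\mathrm P}_-)_{00}$ is multilinear in the $a_j$ and gauge invariant, and its kernel decays exponentially.
A uniform field in the $j$th plane is the sum of the translates of a unit flux, whose Dirac strings may be taken to point away from the origin.
By translation invariance, $\sigma$ is therefore the mixed derivative of the trace per site of $P_-$ with respect to uniform fields in the $m$ coordinate planes.
The generalized St\v reda formula \cite[Sec.~5.6]{PSB} identifies this derivative:
\begin{equation}\label{eq:streda}
    \sigma=\pm(2\pi)^{-m}\Ch\,,
\end{equation}
with a sign depending only on $d$.

\begin{proposition}\label{prop:spectral}
    For $g\in\mathcal D$ we have $T(g)\approx-\sigma\int_\R E^mg(E)\,dE$.
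\end{proposition}
\begin{proof}
    Write $\lambda k+\mu$ for the family $(\lambda k_x+\mu1_x)$.

    \emph{Deformation.}
    Consider a path $b$ of such families along which $\lambda\spec(h)+\mu$ stays away from the support of $G'$.
    We claim that $[s]\tr G(b^a)$ is constant.
    Its derivative is $[s]\tr\bigl(G'(b^a)\,\partial_\varepsilon|_0(b+\varepsilon\dot b)^a\bigr)$.
    Split $\dot b$ into pieces with small supports and apply (FC) to each.
    Near the origin we may replace $b$ by $\lambda h+\mu$. Then $G'(b^a)=0$, since $G'$ vanishes near the spectrum.
    Near the other points of $Z$, all terms are multiples of the commuting projections $1_x$, so nothing depends on $s$.
    Elsewhere we may replace some $a_j$ by a coboundary, and the contribution vanishes by \eqref{eq:covariance}, as in Lemma~\ref{lem:away}.

    \emph{Scaling.}
    Suppose that $g$ is supported in $[-\Delta,\Delta]$, and put $g^\sharp(E)=\frac12g(E/2)$.
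    Deforming $k$ to $2k$ and using $(2k)^a=2k^{2a}$, we obtain
    \begin{equation}\label{eq:scaling}
        T(g^\sharp)\approx[s]\tr G(k^{2a})=2^m\,T(g)\,.
    \end{equation}

    \emph{Translation.}
    Let $g\in\mathcal D$ and $|\mu|\leq\Delta$. Deforming $k$ to $k+\mu$ gives
    \begin{equation}\label{eq:shift}
        T\bigl(g(\,\cdot-\mu)\bigr)\approx p(\mu):=[s]\tr G\bigl((k+\mu)^a-\mu\bigr)\,.
    \end{equation}
    A nested commutator of the $1_x$ alone vanishes.
    So in each term of $(k+\mu)^a-\mu$, the degree in $\mu$ is at most the degree in $s$, with equality exactly for the terms linear in $k$.
    Hence $p$ is a polynomial of degree at most $m$.
    Its coefficient of $\mu^m$ is $[s]\tr G(k^{\mathrm{lin}})$, where $k^{\mathrm{lin}}$ is the part of $(k+1)^a$ that is linear in $k$.

    For the family $k+1$ we have $G^a(f)=f+O(k)$ and $(k+1)^a=1+k^{\mathrm{lin}}+O(k^2)$.
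    By \eqref{eq:covariance}, the derivative of $k^{\mathrm{lin}}$ in the direction $df$ is $i[f,k^{\mathrm{lin}}]$.
    The Peierls substitution $k^{\mathrm P}$ obeys the same rule, and hence so does $b_u=(1-u)k^{\mathrm{lin}}+uk^{\mathrm P}$.
    The traces of the diagonal blocks of $G(b_u)$ and of $G'(b_u)\,\partial_ub_u$ are thus gauge invariant.
    By (FC), their coefficients $[s]$ are negligible away from $Z$.
    They are also negligible near $Z\setminus\{0\}$, where $k\approx0$.
    Near the origin $G'(b_u)\approx0$. Therefore $[s]\tr G(b_u)$ is constant in $u$.
    At $u=1$ and near the origin, $G(b_1)$ agrees up to a negligible error with
    \[
        G(h^{\mathrm P})=G(+\infty)-\Bigl(\int g\Bigr)P_-^{\mathrm P}\,.
    \]
    So the coefficient of $\mu^m$ in $p$ is $\approx-\sigma\int g$.

    The difference of the two sides of \eqref{eq:shift} is negligible on $[-\Delta,\Delta]$ and has a moderate $(m+1)$st derivative.
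    By the Landau--Kolmogorov inequality, its $m$th derivative is negligible.
    At $\mu=0$ this says
    \begin{equation}\label{eq:derivative}
        T(g^{(m)})\approx(-1)^{m+1}m!\,\sigma\int g=-\sigma\int E^mg^{(m)}(E)\,dE\,.
    \end{equation}

    \emph{Conclusion.}
    Let $R(g)=T(g)+\sigma\int E^mg$.
    By \eqref{eq:derivative}, $R(g)\approx0$ whenever the moments of $g$ of order less than $m$ vanish.
    Fix smooth functions $\phi_0,\dots,\phi_{m-1}$ supported in $[-\Delta,\Delta]$ with $\int E^i\phi_j=\delta_{ij}$ for $i,j<m$.
    Then
    \[
        R(g)\approx\sum_{j<m}R(\phi_j)\int E^jg\,.
    \]
    This formula gives $R(\phi_j^\sharp)\approx2^jR(\phi_j)$, whereas \eqref{eq:scaling} gives $R(\phi_j^\sharp)\approx2^mR(\phi_j)$.
    Hence $R(\phi_j)\approx0$ for all $j<m$.
\end{proof}

\subsection{Proof}
\begin{theorem}\label{thm:free}
    The potential $H=\Gamma(h)$ is regular and gapped, and
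    \[
        \nu(H)\approx\frac{W(\beta_LH_Q)}{2\pi\,m!}\approx\pm\tfrac12\Ch\cdot\hat a_{m+1}\,,
    \]
    with a sign depending only on $d$.
\end{theorem}
\begin{proof}
    By Lemma~\ref{lem:gaussian}, only the last equality remains.
    Let $\beta_L\leq\beta\leq2\beta_L$. By homogeneity,
    \[
        W(\beta H_Q)=\beta^m\,[s]\tr F(\beta k^a)\,.
    \]
    Fix a smooth function $F_1$ with $F_1(E)=|E|/4$ for $|E|\geq\Delta$, and write
    \[
        F(\beta E)=\beta F_1(E)+G_\beta(E)\,.
    \]
    Since $F(E)=|E|/4+\frac12\log(1+e^{-|E|})$, the function $G_\beta$ and each of its derivatives are negligible for $|E|\geq\Delta$.
    So we may cut off $G_\beta$ and apply Proposition~\ref{prop:spectral} to its derivative.
    We have
    \[
        G_\beta'(E)=\beta\bigl(F'(\beta E)-\tfrac14\sgn E\bigr)+\beta\bigl(\tfrac14\sgn E-F_1'(E)\bigr)\,.
    \]
    Rescaling the variable in the first summand gives
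    \[
        W(\beta H_Q)\approx\beta^{m+1}w_L-\sigma\int_\R E^m\bigl(F'(E)-\tfrac14\sgn E\bigr)\,dE\,,
    \]
    where $w_L$ does not depend on $\beta$.
    By Lemma~\ref{lem:gaussian}, the left side is constant in $\beta$.
    Comparing $\beta_L$ with $2\beta_L$ shows that $\beta^{m+1}w_L\approx0$.
    Integration by parts now yields
    \[
        W(\beta H_Q)\approx\frac\sigma{m+1}\int_\R E^{m+1}F''(E)\,dE
        =\frac\sigma{2(m+1)}\int_\R\frac{E^{m+1}\,dE}{4\cosh^2(E/2)}\,.
    \]
    By \eqref{eq:fourier}, the last integral is $(m+1)!\,(2\pi/i)^{m+1}\hat a_{m+1}$.
    This is zero for even $m$.
    For odd $m$, \eqref{eq:streda} gives $W(\beta H_Q)\approx\pm\pi\,m!\,\Ch\cdot\hat a_{m+1}$.
\end{proof}

\section{Applications}\label{sec:applications}
In this section $d\equiv2\bmod4$.
Then $\hat a_{m+1}\neq0$, because by \eqref{eq:fourier} it is a nonzero multiple of an even moment of a positive density.
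A \emph{free system} is a potential $\Gamma(h)$ as in Section~\ref{sec:free}, possibly stacked with ancillas carrying a gapped on-site Hamiltonian.
The ancillas do not change $\nu$.

\subsection{Phase diagrams}
\begin{corollary}\label{cor:transition}
    Let $H^u$, $u\in[0,1]$, be a family of gapped potentials whose endpoints are free systems with different Chern numbers.
    Then the family $\beta H^u$, $0\leq\beta\leq\beta_L$, does not cluster.
    The same holds if one endpoint is a free system with $\Ch\neq0$ and the other has commuting terms.
\end{corollary}
\begin{proof}
    Otherwise $\nu(H^0)\approx\nu(H^1)$ by Theorem~\ref{thm:invariance}, which contradicts Theorem~\ref{thm:free}.
\end{proof}

Free systems are regular, so the next statement needs no hypothesis on correlations.

\begin{corollary}
    A free system with $\Ch\neq0$ is not the sum of a potential with commuting terms, whether or not these terms are quadratic.
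\end{corollary}
\begin{proof}
    Such a decomposition would give $\nu\approx0$ by Theorem~\ref{thm:invariance}.
\end{proof}

\subsection{Chiral surfaces}
The surface of $H_Q$ carries chiral fermions in $d-1$ space dimensions.
An interaction that gaps them, in the sense of Definition~\ref{def:gapped} on the sites near $Q$, produces a potential that is frozen everywhere at inverse temperature $\beta_L$ once it is adapted.

\begin{corollary}\label{cor:surface}
    Suppose that $\Ch\neq0$.
    Let $K^u$ be a family of potentials supported in $Q$ and frozen near the origin, such that $K^0=\beta_LH_Q$ and $K^1$ is frozen everywhere.
    Then the family does not cluster.
\end{corollary}
\begin{proof}
    Otherwise $W(K^0)\approx W(K^1)\approx0$ by Theorem~\ref{thm:boundary}, which contradicts Theorem~\ref{thm:free}.
\end{proof}

No symmetry is imposed on the interactions, and $K^1$ may have degenerate ground states.

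\subsection{The zero-temperature conjecture}
We finish by isolating what remains to be shown.
An \emph{evolution} is a unitary generated in unit time by a smoothly time-dependent potential.

\begin{proposition}\label{prop:period}
    Let $H^0,H^1$ be free systems, and suppose that an evolution $U$ takes the ground state of $H^0$ to that of $H^1$.
    Then there is a piecewise linear loop of clustering potentials along which
    \[
        \oint\omega\approx\pm\pi\,m!\,\hat a_{m+1}\bigl(\Ch(H^0)-\Ch(H^1)\bigr)\,.
    \]
    Hence, if all periods of $\omega$ are negligible, the integer $KO$-index is an invariant of ground states under interacting evolutions.
\end{proposition}
\begin{proof}
    By (LR), conjugating $H^0$ along the evolution gives a family of regular gapped potentials.
    So $H'=UH^0U^*$ satisfies $\nu(H')\approx\nu(H^0)$.
    Take adapted decompositions of $H'$ and $H^1$.
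    These Hamiltonians have the same ground state $\Omega$.
    Their convex combinations are adapted and have a uniform spectral gap.
    They satisfy the trace condition of Definition~\ref{def:gapped}, because $\log\tr e^{-K}$ is convex in $K$.

    Consider the triangle with vertices $0$, $\beta_LH'$ and $\beta_LH^1$.
    The two sides at $0$ cluster by regularity, and together they contribute $2\pi\,m!\,(\nu(H')-\nu(H^1))$.
    On the third side the Gibbs state is negligibly close to $\Omega$.
    That side therefore clusters and is frozen, so its contribution is negligible by Theorem~\ref{thm:closed}.
    Now apply Theorem~\ref{thm:free}.
\end{proof}

By Theorem~\ref{thm:closed}, a loop with a nonzero period cannot be contracted through clustering potentials.
We do not know whether such a loop exists in any dimension $d\geq6$.

\appendix
\section{Cumulants of Gibbs states}\label{app:cumulants}
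\begin{proof}[Proof of Lemma~\ref{lem:cumulants}]
    (1) We use Hastings' quantum belief propagation \cite{Hastings}.
    Let $q(t)=\frac2\pi\log\coth(\pi|t|/2)$.
    This function is integrable and decays exponentially, and its Fourier transform is $\tanh(E/2)/(E/2)$.
    For self-adjoint $B$, put $K_\lambda=K+\lambda B$ and
    \[
        \Phi_\lambda(A)=\int_\R q(t)\,e^{itK_\lambda}Ae^{-itK_\lambda}\,dt\,.
    \]
    A computation in an eigenbasis of $K_\lambda$ gives
    \[
        \partial_\lambda e^{-K_\lambda}=-\tfrac12\bigl(\Phi_\lambda(B)e^{-K_\lambda}+e^{-K_\lambda}\Phi_\lambda(B)\bigr)\,.
    \]
    Let $\eta_B$ be the value at $\lambda=1$ of the solution of $\partial_\lambda\eta=-\frac12\Phi_\lambda(B)\eta$ with $\eta(0)=1$. Then
    \begin{equation}\label{eq:qbp}
        \tr e^{-K-B}/\tr e^{-K}=\langle\eta_B^*\eta_B\rangle\,.
    \end{equation}

    Take $B=\sum_i\varepsilon_iB_i=B'+B''$, where $B'$ and $B''$ collect the two groups, localized in $Y'$ and $Y''$.
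    Expand modulo all $\varepsilon_i^2$.
    The Dyson series for $e^{itK_\lambda}B'e^{-itK_\lambda}$ is then finite, and its coefficients are polynomially bounded in $L$ and $t$.
    So the times $|t|>(\log L)^2$ contribute negligibly to $\Phi_\lambda(B')$.
    For shorter times, (LR) shows that every term involving $B''$ is negligible and that the other terms are localized in $Y'$.
    The same holds with the two groups exchanged.

    It follows that $\eta_B\approx\eta_{B'}\eta_{B''}$, where the factors are even and localized in $Y'$ and $Y''$, respectively.
    Clustering gives
    \[
        \langle\eta_B^*\eta_B\rangle\approx\langle\eta_{B'}^*\eta_{B'}\rangle\,\langle\eta_{B''}^*\eta_{B''}\rangle\,.
    \]
    Taking logarithms in \eqref{eq:qbp} shows that the coefficient of $\varepsilon_0\cdots\varepsilon_n$ is negligible.

    (2) By Duhamel's formula, the cumulant is a polynomial in integrals of
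    \[
        \tr\bigl(\rho^{t_1}B_{i_1}\cdots\rho^{t_r}B_{i_r}\bigr)
    \]
    over simplices $t_1+\dots+t_r=1$, with distinct indices $i_1,\dots,i_r$.
    These traces are moderate by H\"older's inequality.
    Each monomial contains a factor in which some index is nonzero.
    In that factor some $t_j$ is at least $1/r$, and $\rho^{t_j}$ is cyclically adjacent to some $B_i$ with $i\geq1$.
    Complex interpolation gives
    \[
        \|B_i\rho^t\|_{1/t}\leq\|B_i\|^{1-2t}\,\|B_i\rho^{1/2}\|_2^{2t}\qquad(0<t\leq\tfrac12)\,,
    \]
    and H\"older's inequality gives $\|B_i\rho^t\|_{1/t}\leq\|B_i\rho^{1/2}\|_2$ for $\frac12\leq t\leq1$.
    The same bounds hold for the adjoint $\rho^tB_i$.
    One more application of H\"older's inequality shows that the factor is negligible, uniformly on the simplex.
\end{proof}

\end{document}
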